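\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\p{\partial}
\newcommand\ve{\varepsilon}
\newcommand\vp{\varphi}
\newcommand\im{\operatorname{Im}}
\newcommand\lst{\lambda_{\rm st}}

\begin{document}

\title{\bf Nijenhuis tensors, Levi forms and almost complex structures
without closed pseudoholomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we ask whether the topology of an almost complex manifold
alone, with no taming symplectic form, can force the existence of a closed
pseudoholomorphic curve. We prove that in real dimension at least six it
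never does: every almost complex structure on a closed manifold is homotopic
to one without such curves. This applies in particular to $S^6$ and to
$\C P^n$, $n\ge3$.

In dimension four we obtain, in every homotopy class, a structure with
exactly two closed curves. Both are null-homologous tori.

The obstruction we use is the Levi form. We prescribe it on two special
domains, built from a four-manifold whose Nijenhuis distribution has no
closed leaves. The rest of the manifold is made into a Liouville cobordism.
\end{abstract}

\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

Let $(M^{2n},j)$ be a closed connected almost complex manifold, $n\ge2$. A
mapping $u$ of another almost complex manifold $(L^{2l},j_L)$ to $M$ is
pseudoholomorphic (PH) if $j\circ du=du\circ j_L$. By a {\it closed curve\/}
we mean a nonconstant PH-mapping of a closed connected Riemann surface, of
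any genus and with any singularities.

For $l>1$ the existence of PH-mappings is obstructed already at a point.
Kruglikov \cite{K1} obtained the obstructions by prolonging the
Cauchy-Riemann equation. The first of them is the Nijenhuis tensor $N_j$, and
it can be given any admissible value by a choice of the 1-jet of $j$. A
generic structure has no PH-submanifolds of intermediate dimension $2<2l<2n$
\cite{K2}.

For $l=1$ there is no local obstruction \cite{NW}, and closed curves are
often unavoidable. Every structure on $\C P^n$ tamed by the standard
symplectic form has a rational curve through any two points \cite{Gr}, and
Seiberg-Witten theory produces curves for tamed structures on many
four-manifolds \cite{T}. Even without taming, every closed almost complex
manifold carries a nonzero closed positive current of bidimension $(1,1)$
\cite{Su}. This leads to the following problem, which is the
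pseudoholomorphic counterpart of Seifert's problem on closed orbits of vector
fields \cite{W,Ku}.

\medskip
{\it Does every homotopy class of almost complex structures on a closed
manifold contain a structure without closed curves?}
\medskip

Such structures are known on particular manifolds, for example on tori, K3
surfaces and Inoue surfaces \cite{In}. Transversality removes the simple
curves of negative index \cite{MS}, but no small perturbation removes the
lines of $\C P^n$. To our knowledge the problem has not been answered before
even for $\C P^n$ or for $S^6$.

We prove that the answer is positive for all $M$ and all homotopy classes
when $n\ge3$ (theorem~\ref{main}). For $n=2$ we remove all closed curves
except two null-homologous tori (theorem~\ref{four}). We do not know whether
these two can be removed.

Our obstruction, like those of \cite{K1}, is pointwise, and we
prescribe it through the 1-jet of the structure. A curve
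which touches a hypersurface has to satisfy a condition on the Levi form. We
choose the 1-jet of $j$ along two families of hypersurfaces so that this
condition fails. The families degenerate only over a four-manifold $X$, in
which a closed curve would have to be tangent to the distribution $\im N_j$
studied in \cite[section 6.1]{K1}. This distribution has no closed leaves.

The other ingredients come from contact topology. We use the existence
theorem for Liouville cobordisms of Eliashberg and Murphy \cite{EM} and the
overtwistedness criterion of Casals, Murphy and Presas \cite{CMP}. Chapter~3
adapts a construction of Bourgeois \cite{Bo}. The forms on $X$ are those of
Geiges \cite{Ge1} and Mitsumatsu \cite{Mi}. The boundary in section 4.2 is
modelled on the blown-down Giroux torsion of Massot, Niederkr\"uger and Wendl
\cite{MNW}.

The paper is arranged as follows. Chapter~1 describes the obstruction.
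Chapter~2 introduces $X$ and a closed manifold $Z^{2n-2}$ without closed
curves. In chapter~3 we compute Levi forms on products with $X$. In chapter~4
we construct a concave domain which closed curves cannot enter and a convex
domain which contains none. In chapter~5 we join these domains inside an
arbitrary manifold. The appendix shows that this can be done in any homotopy
class.

\chapter{Levi form as the obstruction for curves}

For a function $t$ put $d^ct=-dt\circ j$. Differentiating the equation
$u_y=ju_x$ of a PH-curve once, we get
\begin{equation}\label{lap}
\Delta(t\circ u)=dd^ct(u_x,ju_x).
\end{equation}
A 2-form $\omega$ is {\it semipositive\/} if $\omega(v,jv)\ge0$ for all $v$.
It {\it tames\/} $j$ if the inequality is strict for $v\ne0$.

\begin{dfn}
A {\it CR-pair\/} on a manifold $Y$ is a nowhere vanishing 1-form $\eta$
together with a complex structure on $\ker\eta$. The pair is {\it convex\/}
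if $d\eta$ tames this complex structure. A regular level of a function $t$ on
an almost complex manifold is convex if the pair induced by $d^ct$ and $j$ is
convex.
\end{dfn}

Convexity is unchanged when $\eta$ is multiplied by a positive function. It
implies that $\ker\eta$ is a contact structure.

\begin{lem}\label{max}
Let $u:C\to M$ be a closed curve.

(a) Suppose that $t$ is defined near a compact convex level $\{t=c\}$ and that
$t\circ u\le c$ wherever it is defined. Then $u$ misses this level.

(b) Let $\lambda$ be a 1-form defined near $u(C)$, with $d\lambda$
semipositive. Then $u^*d\lambda=0$, and $u$ misses the set where $d\lambda$
tames $j$.
\end{lem}

\begin{proof}
(a) For large $\Lambda$ the form $dd^ce^{\Lambda t}$ tames $j$ near the level.
By (\ref{lap}) and the strong maximum principle, $t\circ u$ is constant near
any point where it equals $c$. Then (\ref{lap}) gives $du=0$ near that point.
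So the fibre of $u$ through it is open and closed, and $u$ is constant.

(b) The form $u^*d\lambda$ is nonnegative and has integral zero. Hence it
vanishes, and $du=0$ over the open set where $d\lambda$ tames $j$. We conclude
as in (a).
\end{proof}

The Levi forms of a family of hypersurfaces can be prescribed freely. Let
$(\eta_t,j_t)$, $t\in I$, be a smooth family of CR-pairs on $Y$, and let $R_t$
be vector fields with $\eta_t(R_t)>0$. Define a structure on $Y\times I$ by
\begin{equation}\label{collar}
j|_{\ker\eta_t}=j_t,\qquad j\p_t=R_t.
\end{equation}
Then $d^ct=\eta_t/\eta_t(R_t)$. Thus a level of $t$ is convex exactly when the
corresponding pair is convex.

\begin{lem}\label{join}
Two germs of almost complex structures along compact convex levels, inducing
the same cooriented contact structure, can be joined by a collar all of whose
levels are convex.
\end{lem}

\begin{proof}
Each germ has the form (\ref{collar}): take for $\p_t$ a vector field with
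$dt=1$ and $d^ct=0$. For a fixed cooriented contact structure, the tamed
complex structures on it and the positively transverse vector fields form a
contractible space. We join the two families through this space.
\end{proof}

\chapter{A Nijenhuis distribution without closed leaves}

\begin{ex}
Let $x,y$ be eigencoordinates of the matrix
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, whose eigenvalues
are $e^{-T}$ and $e^T$. Fix $\ell>0$, to be chosen large in section 4.2. Let
$S$ be the quotient of $(\R^2/\ell\Z^2)\times\R$ by
$(x,y,\tau)\mapsto(e^{-T}x,e^Ty,\tau+T)$. It has the coframe
$$
a=e^\tau dx,\quad b=e^{-\tau}dy,\quad d\tau;\qquad
da=d\tau\wedge a,\quad db=b\wedge d\tau.
$$
Put $X=S\times\R/2\pi\Z$, with the coordinate $\theta$ on the circle. Define
$j_X$ by the $(1,0)$-forms
$$
\sigma=b+i\,d\tau,\qquad \kappa=d\theta+ia.
$$
The form $d\sigma=db=\frac i2\sigma\wedge\bar\sigma$ has type $(1,1)$, while
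$d\kappa=i\,d\tau\wedge a$ has a nonzero $(0,2)$-part. Therefore
$\im N_{j_X}=\ker\sigma$. This distribution is the kernel of the exact
semipositive form $db$. Its leaves are products of the $\theta$-circle with
lines of irrational slope in the torus fibres of $S$.
\end{ex}

From here to the end of section 5.1 we assume $n\ge3$ and put $m=n-3$.

Let $T^{2m}=(\R/2\pi\Z)^{2m}$, with coordinates $s_1,\dots,s_{2m}$, be the
product of $m$ square elliptic curves. Choose real numbers $c_i$ such that
$1,c_1,\dots,c_{2m}$ are linearly independent over $\mathbb Q$. On
$Z=T^{2m}\times X$ define $j_Z$ by the $(1,0)$-forms of $T^{2m}$ together with
$$
\sigma\quad\text{and}\quad\kappa_c=d\theta+\sum c_i\,ds_i+ia.
$$
In the local coordinate $\theta'=\theta+\sum c_is_i$ this is the product
structure. For $m=0$ we have $Z=X$.

\begin{prop}\label{Z}
The manifold $(Z^{2n-2},j_Z)$ has no closed curves.
\end{prop}

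\begin{proof}
Let $u$ be a PH-mapping of a closed connected surface to $Z$. Lemma
\ref{max}(b), applied to $db$, gives $u^*\sigma=0$. So the projection of $u$
to $S$ lies in one irrational line, and $u^*a$ is exact. The form
$u^*\kappa_c$ is closed and of type $(1,0)$, hence holomorphic. Its imaginary
part is exact, so it vanishes.

Now $u^*(d\theta+\sum c_i\,ds_i)=0$. The periods of $u^*d\theta$ and
$u^*ds_i$ lie in $2\pi\Z$, so by the choice of the $c_i$ they are all zero.
The holomorphic 1-forms of $T^{2m}$ therefore pull back to zero. Hence $du=0$.
\end{proof}

\chapter{Levi forms on products}

Let $(Y^{2p+1},\beta)$ be a contact manifold with Reeb field $R$. Let $j_Y$ be
a complex structure on $\xi=\ker\beta$ tamed by $d\beta$. Define the bracket
of two functions by
$$
\{g,h\}\,(d\beta)^p=p\,dg\wedge dh\wedge(d\beta)^{p-1}\quad\text{on }\xi,
$$
and let it be zero if $p=0$. For a constant $f>0$ and a function
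$\mu=\mu_1+i\mu_2:Y\to\C$ consider on $Y\times X$ the form
$$
\eta=\beta+fb+\im(\mu\kappa)=\beta+fb+\mu_1a+\mu_2d\theta.
$$

Let $\Pi=\ker\eta\cap\ker\kappa$. Projection along $R$ identifies $\Pi$ with
the sum of $\xi$ and $\ker\kappa\subset TX$. Under this identification
$d\eta|_\Pi$ becomes $\Omega=d\beta+f\,b\wedge d\tau$, and $\Omega$ tames the
complex structure $j_Y\oplus j_X$. Let $K$ be the $d\eta$-orthogonal
complement of $\Pi$ in $\ker\eta$. We give $K$ the complex structure for which
$\kappa:K\to\C$ is complex linear. This defines a complex structure $j_\eta$
on $\ker\eta=\Pi\oplus K$.

\begin{lem}\label{Q}
The pair $(\eta,j_\eta)$ is convex wherever
$$
Q(\mu)=\{\mu_1,\mu_2\}+2\mu_1R\mu_2-\mu_2R\mu_1>0.
$$
If $(f,\mu)$ is replaced by $(\ve,\ve^2\mu)$, the pair extends smoothly to
$\ve=0$, where it equals $(\beta,j_Y\oplus j_X)$.

The same holds with $X$ replaced by the torus $T^2$ with
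$\kappa=d\theta+i\,dx$. In this case $b$ and $d\tau$ are omitted, and the
coefficient $2$ in $Q$ is replaced by $1$.
\end{lem}

\begin{proof}
Write $d\mu_i=d_\xi\mu_i+(R\mu_i)\beta$. On $\ker\eta$ we have
$\beta=-fb-\mu_1a-\mu_2d\theta$, and so
$$
d\eta=\Omega+A_1\wedge a+A_2\wedge d\theta
+(\mu_1R\mu_2-\mu_2R\mu_1)\,d\theta\wedge a,
$$
$$
A_1=d_\xi\mu_1+\mu_1d\tau-f(R\mu_1)b,\qquad A_2=d_\xi\mu_2-f(R\mu_2)b.
$$
The bracket of $A_1$ and $A_2$ with respect to $\Omega$ equals
$\{\mu_1,\mu_2\}+\mu_1R\mu_2$. Comparing top exterior powers we get
$d\eta|_K=Q(\mu)\,d\theta\wedge a$. The subspaces $\Pi$ and $K$ are orthogonal
and $j_\eta$-invariant, and the first claim follows.

The plane $K$ is the graph of a linear map from $\ker\sigma$ to $\Pi$ given,
up to signs, by the vectors $\Omega^{-1}A_i$. For the data $(\ve,\ve^2\mu)$
the forms $A_i$ are divisible by $\ve^2$, and $\Omega^{-1}$ has a simple pole
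at $\ve=0$. This proves the second claim.

For the torus the term $\mu_1d\tau$ is absent, which removes one summand
$\mu_1R\mu_2$.
\end{proof}

The function in the next lemma is the one used by Bourgeois \cite{Bo}.

\begin{lem}\label{book}
Every closed cooriented contact manifold has a contact form $\beta$ and a
function $\mu$ such that $Q(\mu)>0$ in both versions of lemma \ref{Q}.
\end{lem}

\begin{proof}
On the circle take $\beta=d\vp$ and $\mu=e^{i\vp}$. In higher dimensions,
Giroux's theorem \cite{Gi} (see also \cite[section 7.3]{Ge2}) gives an open
book with angular coordinate $\vartheta$ and a contact form $\beta$ with the
following properties. Off the binding, $R\vartheta>0$. Near the binding,
$$
\beta=h_1(r)\beta_0+h_2(r)d\vartheta,\qquad h_1>0,\quad h_1h_2'-h_1'h_2>0
\ \text{ for }r>0.
$$
Here $\beta_0$ is a contact form on the binding, and $(r,\vartheta)$ are polar
coordinates on the normal disc. In this neighbourhood $Rr=0$ and
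$\{r,\vartheta\}>0$.

Put $\mu=\varrho(r)e^{i\vartheta}$, where $\varrho$ is nondecreasing, equals
$r$ near zero, and is constant outside the neighbourhood. Then
$\{\mu_1,\mu_2\}\ge0$, with strict inequality on the binding. Off the binding
the remaining part of $Q$ is $(R\vartheta)(2\mu_1^2+\mu_2^2)$ or
$(R\vartheta)|\mu|^2$, and it is positive.
\end{proof}

\begin{prop}\label{path}
On $S^1\times Z$ there is a smooth family of CR-pairs $(\eta_\delta,j_\delta)$,
$0\le\delta\le\delta_0$, which equals $(d\vp,j_Z)$ for $\delta=0$ and is
convex for $\delta>0$.
\end{prop}

\begin{proof}
We add the factors of $Z$ one at a time: first the $m$ elliptic curves, then
$X$. We start from the constant family $d\vp$ on $S^1$.

Suppose the family is constructed on $Y$. Apply lemma \ref{book} at
$\delta=\delta_0$ and transport the result by Gray stability. This gives forms
$\beta_\delta=g_\delta\eta_\delta$ with $g_\delta>0$ and functions
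$\mu_\delta$ with $Q(\mu_\delta)>0$. They depend smoothly on $\delta>0$. On
$Y\times X$ put
$$
\eta_{\delta,\ve}=g_\delta^{-1}
\bigl(\beta_\delta+\ve b+\ve^2\im(\mu_\delta\kappa)\bigr),
$$
with the complex structure of lemma \ref{Q}. On $Y\times T^2$ use the same
formula without $b$. These pairs are smooth for $\delta>0$, $\ve\ge0$. They
are convex for $\ve>0$, and for $\ve=0$ they are the products of
$(\eta_\delta,j_\delta)$ with the new factor.

Take $\ve(\delta)=\sum\ve_i\chi_i(\delta)$, where $\{\chi_i\}$ is a locally
finite partition of unity on $(0,\delta_0]$ with compact supports. If the
numbers $\ve_i>0$ decrease fast enough, the difference between the pairs at
$(\delta,\ve(\delta))$ and at $(\delta,0)$ tends to zero with all derivatives
as $\delta\to0$. The resulting family is smooth at $\delta=0$.

In the last step we use $\kappa_c$ instead of $\kappa$. In the local
coordinate $\theta'$ this is the same construction. It is invariant under
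translations of $\theta'$, and hence globally defined.
\end{proof}

\chapter{Two special domains}

\section{A concave domain which closed curves cannot enter}

Let $A=Z\times\{|w|\le e\}$ and write $w=e^{-t-i\vp}$. On $\{|w|\le1\}$ take
the product structure. For $-1\le t<0$ use (\ref{collar}) with $R_t=\p_\vp$
and with the pairs of proposition \ref{path} at $\delta=\delta_0e^{1/t}$. Here
$\delta_0$ is so small that $\eta_\delta(\p_\vp)>0$. We get a smooth structure
on $A$. The function $t$ increases into $A$, and all its levels with $t<0$ are
convex.

\begin{prop}\label{A}
Let $A$ be contained in a ball of an almost complex manifold $M^{2n}$ whose
structure extends that of $A$. Then no closed curve of $M$ meets $A$.
\end{prop}

\begin{proof}
Let $h(w)$ be positive for $|w|<1$ and zero elsewhere. The semipositive form
$ih\,dw\wedge d\bar w$ is closed and has compact support in a ball, so it is
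exact on $M$. Suppose that a closed curve $u$ meets $\{|w|<1\}$. By lemma
\ref{max}(b), $w\circ u$ is locally constant there. So the curve lies in one
fibre $Z\times\{w\}$, contrary to proposition \ref{Z}.

Thus $t\circ u\le0$. Suppose that the value $0$ is attained. The form $dd^ct$
vanishes for $t\ge0$, so it is $O(|t|)$. By (\ref{lap}) the function
$v=-t\circ u\ge0$ satisfies $\Delta v\le\mathrm{const}\cdot v$ near its zeros.
The strong maximum principle gives $v\equiv0$. Then $w\circ u$ is holomorphic
and of constant modulus, so the curve again lies in one fibre.

If the curve meets $A$, the maximum of $t\circ u$ is therefore attained on a
convex level. This contradicts lemma \ref{max}(a).
\end{proof}

\section{A convex domain with overtwisted boundary}

Overtwistedness is understood in the sense of \cite{BEM}. Let
$\lst=\im(\bar z\cdot dz)$ on $\C^m$. We need the following result.

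\medskip\noindent
{\bf Theorem} \cite[theorem 3.2]{CMP}. {\it If $(Y,\ker\beta)$ is overtwisted,
then $(Y\times\C,\ker(\beta+\lst))$ is overtwisted.}
\medskip

By iteration the same holds for $Y\times\C^m$. An overtwisted disc is compact,
so a sufficiently large compact part of the product is already overtwisted.

\begin{prop}\label{B}
There is a compact almost complex manifold $B^{2n}$ without closed curves
whose boundary is connected, convex and overtwisted.
\end{prop}

\begin{proof}
$1^\circ$. {\it A six-manifold.} Put $\mu=i+w^2$, $w\in\C$. The set
$\{\mu_2<0\}$ has two components. Remove one of them and call the remaining
surface $\Sigma$. It is diffeomorphic to a closed half-plane.

Let $P$ be obtained from $\Sigma\times X$ by collapsing the $\theta$-circles
over $\p\Sigma$. Near the collapsed set the smooth coordinates are $\mu_1$ and
$\sqrt{\mu_2}\,e^{i\theta}$. Then $P\cong S\times\R^3$. We identify $X$ with
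$\{w=0\}\subset P$.

Let $\gamma$ be a 1-form on $\Sigma$ which is supported in $\{|w|<1/2\}$ and
equals $\im(\bar w\,dw)$ near zero. Put
$$
\alpha=b+\mu_1a+\mu_2d\theta+\gamma.
$$
This form is smooth on $P$, and
$$
(d\alpha)^3=6\,b\wedge d\tau\wedge d\mu_1\wedge a\wedge d\mu_2\wedge d\theta.
$$
So $d\alpha$ is symplectic on $P\setminus X$, including the collapsed set.

On $\{|\mu|\ge2\}$ the Liouville field is
$-\p_\tau+2\mu_1\p_{\mu_1}+\mu_2\p_{\mu_2}$. Hence this region is a half
symplectization $Y_0\times[1,\infty)$ with $\alpha=r\alpha_0$. Here
$Y_0=\{|\mu|=2\}\cong S\times S^2$ and
\begin{equation}\label{Y0}
\alpha_0=b+\mu_1a+\mu_2d\theta,\qquad\mu=2e^{i\vp},\quad0\le\vp\le3\pi.
\end{equation}

We define $j_P$ near $X$ as in chapter~3. On $\ker\kappa$ the $(1,0)$-forms are
$dw$ and $\sigma$. On the $d\alpha$-orthogonal complement $K$ of $\ker\kappa$
the $(1,0)$-form is $\kappa$. The computation of lemma \ref{Q}, now with
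$\Omega=d\gamma+b\wedge d\tau$, $A_1=d\mu_1+\mu_1d\tau$ and $A_2=d\mu_2$, gives
$$
d\alpha|_K=2|w|^2d\theta\wedge a.
$$
Thus $j_P$ is compatible with $d\alpha$ off $X$. Along $X$ the forms $A_i$
vanish, so $X$ is a PH-submanifold with the structure $j_X$.

Extend $j_P$ to a structure compatible with $d\alpha$ on $P\setminus X$ and
cylindrical on the end, so that $d^cr=\alpha$ there. By lemma \ref{max}(b) a
closed curve in $P$ lies in $X$. By proposition \ref{Z} with $m=0$, there is
none.

\smallskip
$2^\circ$. {\it The manifold $Y_0$ is overtwisted for large $\ell$.} Near the
closed orbit $\{x=y=0\}$ of $\p_\tau$ we use the coordinates $x'=e^\tau x$,
$y'=e^{-\tau}y$ and $\tau\in\R/T\Z$. Any compact range of these coordinates
embeds in $S$ when $\ell$ is large. With $q=y'-\mu_1x'$ the form (\ref{Y0})
becomes
$$
\alpha_0=\beta_1+dq+q\,d\tau,\qquad
\beta_1=2\mu_1dx'+x'd\mu_1+\mu_2d\theta.
$$
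The form $\beta_1$ lives on $Y_1=\R\times S^2$, and
$$
\beta_1\wedge d\beta_1=4(2\cos^2\vp+\sin^2\vp)\,dx'\wedge d\vp\wedge d\theta.
$$
It is a contact form, also at the poles. The disc $\{x'=0,\ \vp\le\pi\}$ is
tangent to $\ker\beta_1$ along its boundary, so $Y_1$ is overtwisted. The Reeb
field of $\beta_1$ is a combination of $\p_{x'}$ and $\p_\theta$ with
coefficients depending only on $\vp$. Hence it is complete.

A disc of any radius in $(\C,d\lst)$ embeds symplectically in the cylinder with
coordinates $(q,\tau)$. On such a disc $dq+q\,d\tau=\lst+dF$ for some function
$F$. The Reeb flow of $\beta_1$ for the time $-F$ transforms $\alpha_0$ into
$\beta_1+\lst$. So any given compact part of $(Y_1\times\C,\beta_1+\lst)$
embeds in $Y_0$ for large $\ell$. By the theorem above we can fix $\ell$ so
that $Y_0$ is overtwisted.

If $n=3$ we take $B=P\setminus\{r>2\}$, and the proof is finished. Let now
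$m\ge1$.

\smallskip
$3^\circ$. {\it Thickening.} Fix an integer $k\ge2$. On $P\times\C^m$ take the
structure whose $(1,0)$-forms are those of $P$ and the components of
$$
Dz=dz+\tfrac ikz\alpha.
$$
The projection to $P$ is pseudoholomorphic with fibres $\C^m$, so there are no
closed curves. We have
$$
\tfrac12d^c|z|^2=\lst+\tfrac1k|z|^2\alpha,\qquad
\tfrac12dd^c|z|^2=i\sum Dz_s\wedge\overline{Dz_s}+\tfrac1k|z|^2d\alpha.
$$
Let $\psi(r)$ be a convex nondecreasing function, equal to $0$ for $r\le3/2$
and to $r-2$ for $r\ge3$. Extend it by zero to $P$, and put
$$
\rho=|z|^2+\psi/k,\qquad B=\{\rho\le2\}.
$$
On $\{\rho\ge1\}$ the function $\rho$ has no critical points, and $dd^c\rho$
tames the structure at all points which do not lie over $X$. The boundary of
$B$ is connected.

\smallskip
$4^\circ$. {\it The Levi form over $X$.} Near $X$ the levels of $\rho$ are the
levels of $t=\log|z|$. The structure there has the form (\ref{collar}), with a
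pair independent of $t$ and with $R_t$ the generator of $z\mapsto e^{is}z$.

Introduce locally $\zeta=e^{i\theta/k}z/|z|\in S^{2m-1}$. Since
$\alpha=d\theta+\gamma+b+\im(w^2\kappa)$, we get
$$
k\,d^ct=\beta+b+\im(w^2\kappa),\qquad\beta=\gamma+k\lst(\zeta).
$$
Here $\beta$ is a contact form on the product of a small $w$-disc with
$S^{2m-1}$. The complex structure on the level is the structure $j_\eta$ of
chapter~3 for the data $(1,w^2)$. Indeed, the two agree on $\Pi$, and the plane
$K$ is the lift along the Reeb field of the plane $K$ from $1^\circ$.

The function $\nu=\sum\zeta_s^k$ is single-valued, and $R\nu=i\nu$. At $w=0$ we
have
$$
Q(\nu)=\{\nu_1,\nu_2\}+2\nu_1^2+\nu_2^2>0.
$$
To see this, note that the bracket is a positive multiple of $|d_\xi\nu|^2$,
because $\nu$ is the restriction of a holomorphic polynomial. This polynomial
is homogeneous with an isolated critical point, so $\nu$ and $d_\xi\nu$ have no
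common zeros on the sphere.

Let $\chi(w)$ be a cut-off function supported in the small disc and equal to
$1$ near zero. The expression $Q$ is quadratic, and $Q(w^2)=2|w|^2$. The mixed
term of $w^2$ and $\chi\nu$ is $O(|w|^2)$. Indeed, $d_\xi(w^2)=O(|w|)$ pairs
only with the derivative of $\chi\nu$ along the lifted $w$-directions, which is
$O(|w|)$ since $\gamma=O(|w|)$; the other mixed terms contain $w^2$ itself.
Hence, with positive constants $c,C$,
$$
Q(w^2+\ve\chi\nu)\ge(2-C\ve)|w|^2+c\ve^2>0
$$
for small $\ve>0$.

Choose a small smooth function $\ve(t)$ which vanishes for $t\le0$ and is
positive for $t>0$. In (\ref{collar}) replace the pair by the one defined by
the data $(1,w^2+\ve(t)\chi\nu)$. The structure changes only over the support
of $\chi$ and only for $\rho>1$. Now all levels $\rho>1$ are convex. By lemma
\ref{max}(a) a closed curve in $B$ lies in $\{\rho\le1\}$. There the structure
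is unchanged, so there are no closed curves.

\smallskip
$5^\circ$. {\it The boundary is overtwisted for large $k$.} Put $s=|z|^2$. The
part of $\p B$ with $r\ge3$ is $Y_0\times\{s\le2-1/k\}$, and on it
$r=2+k(2-s)$. The contact form is
$$
\tfrac12d^c\rho=\lst+G(s)\alpha_0,\qquad
G(s)=\bigl(s+\tfrac12\bigr)\bigl(2-s+\tfrac2k\bigr).
$$
The function $s/G(s)$ is increasing. In the coordinate $z'=z/\sqrt G$ the
contact structure is therefore $\ker(\alpha_0+\lst)$ on the product of $Y_0$
with a ball. The radius of this ball tends to infinity with $k$. By
$2^\circ$ and the theorem above, $\p B$ is overtwisted for large $k$.
\end{proof}

\chapter{Almost complex structures without closed curves}

We state the theorem of Eliashberg and Murphy in the form we need. Let
$W^{2n}$, $n\ge2$, be a compact connected almost complex manifold. Suppose that
its boundary is the union of two nonempty convex levels $\p_-W$ and $\p_+W$.
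The defining function increases into $W$ along $\p_-W$ and out of $W$ along
$\p_+W$. Let $\xi_\pm$ be the induced contact structures.

\medskip\noindent
{\bf Theorem} \cite[theorem 1.1]{EM}. {\it Suppose that $\xi_-$ is
overtwisted. If $n=2$, suppose that $\xi_+$ is overtwisted as well. Then $W$
carries a Liouville form $\lambda$ with negative end $\xi_-$ and positive end
$\xi_+$. The structures compatible with $d\lambda$ and cylindrical near $\p W$
are homotopic to the given one, through structures which induce convex pairs on
the cooriented distributions $\xi_\pm$.}

\section{Dimension at least six}

\begin{theorem}\label{main}
Every almost complex structure on a closed connected manifold of dimension
$2n\ge6$ is homotopic to a structure without closed curves.
\end{theorem}

\begin{proof}
By proposition \ref{emb} of the appendix we can embed $A$ and $B$ in disjoint
balls of $M$ so that their structures are homotopic to the restrictions of the
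given one. After a homotopy we may assume that the structure of $M$ extends
those of $A$ and $B$.

Let $W$ be the closure of $M\setminus(A\cup B)$. It is connected, because
$\p A$ and $\p B$ are connected. Apply the theorem above with $\p_-W=\p B$ and
$\p_+W=\p A$. Take on $W$ a structure compatible with $d\lambda$ and
cylindrical near the boundary. Join it to $A$ and $B$ by the collars of lemma
\ref{join}. We obtain a structure $j$ on $M$. The homotopy in the theorem keeps
the boundary data in the contractible space used in that lemma, so $j$ is
homotopic to the given structure.

Suppose that $u$ is a closed curve for $j$.

$1^\circ$. By proposition \ref{A} it misses $A$. The levels of the collar
between $\p_+W$ and $A$ are convex and increase towards $A$. By lemma
\ref{max}(a) the curve misses this collar as well.

$2^\circ$. Near $\p_-W$ write $\lambda=e^s\lambda_-$, $s\ge0$. Let $\chi(s)$ be
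a smooth nondecreasing function which vanishes for $s\le0$, is positive for
$s>0$, and equals $1$ outside the cylindrical neighbourhood. The form
$\chi\lambda$ extends by zero over $B$ and its collar, so it is defined near the
curve. Its differential $\chi'ds\wedge\lambda+\chi\,d\lambda$ is semipositive
and tames $j$ in the interior of $W$. By lemma \ref{max}(b) the curve misses
the interior of $W$.

$3^\circ$. The levels of the collar between $B$ and $\p_-W$ are convex and
increase away from $B$. By lemma \ref{max}(a) the curve lies in $B$. This
contradicts proposition \ref{B}.
\end{proof}

\begin{cor}
The sphere $S^6$ and the spaces $\C P^n$, $n\ge3$, carry almost complex
structures without closed curves, homotopic to the standard ones. Every
PH-mapping of a connected projective manifold to a structure from theorem
\ref{main} is constant.
\end{cor}

Indeed, any two points of a connected projective manifold lie on a connected
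algebraic curve.

\begin{rk}
The closed positive currents of \cite{Su} are still present. For example, the
leaves of $\im N_{j_X}$ in $X\subset B$ carry one. It is null-homologous, and
it is not a curve because these leaves are not closed.
\end{rk}

\section{Dimension four}

For $n=2$ the place of $X$ is taken by a torus, which is itself a closed curve.

\begin{theorem}\label{four}
Every almost complex structure on a closed connected four-manifold is homotopic
to one for which the images of closed curves are exactly two embedded
null-homologous tori. In particular, this structure has no rational curves.
\end{theorem}

\begin{proof}
$1^\circ$. Repeat step $1^\circ$ of proposition \ref{B} with the circle in
place of $S$. Thus $a=dx$, $X=T^2$, the forms $b$ and $d\tau$ are omitted, and
the Liouville field is $\mu_1\p_{\mu_1}+\mu_2\p_{\mu_2}$. We get a convex
domain $B\cong S^1\times D^3$ in which every closed curve has image $X$. Its
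boundary contains the overtwisted disc $\{x=0,\ \vp\le\pi\}$.

$2^\circ$. On $A_0=T^2\times\{|w|\le1\}$ take the structure with the
$(1,0)$-forms $\kappa=d\zeta$ and $dw+w^2\bar\kappa$, where $\zeta=\theta+ix$.
This is Serre's example of a concave neighbourhood of an elliptic curve. It is
integrable, and $w/(1-w\bar\zeta)$ is a local holomorphic equation of the torus
$E=\{w=0\}$.

Off $E$ put $v=1/w$. Then $\zeta$ and $V=v-\bar\zeta$ are local holomorphic
coordinates, so the function $|v|^2=|V+\bar\zeta|^2$ is strictly
plurisubharmonic. On $\p A_0=T^3$, with $v=e^{i\vp}$, the induced contact form
is proportional to $d\vp+2\im(e^{i\vp}\kappa)$.

The $\theta$-circle $\{\vp=0,\ x=0\}$ is Legendrian, and its contact framing is
the product framing of $T^3$. Stabilize it once and perform contact
$(+1)$-surgery. We use two standard facts \cite{DG,OS}. Such a surgery on a
stabilized knot gives an overtwisted manifold $Y'$, and it is cancelled by a
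Legendrian surgery. Hence there is a Liouville cobordism $H$ with negative end
$Y'$ and positive end $\p A_0$. Give $H$ a compatible structure, cylindrical
near the boundary, and join it to $A_0$ by lemma \ref{join}.

Smoothly, $A=A_0\cup H$ is $A_0$ with one 2-handle attached along the
$\theta$-circle with the product framing. So $A$ embeds in $\R^4$ as a
neighbourhood of a standard torus in $\R^3$ together with a meridian disc.

$3^\circ$. The domain $B$ has the homotopy type of a circle. The domain $A$ has
the homotopy type of a 2-complex with $H_2(A)=\Z[E]$ and $H^2(A)=\Z$, and
$c_1[E]=0$. By the obstruction theory recalled in the appendix, both structures
are homotopic to the restrictions of the standard structure of $\R^4$ under
orientation preserving embeddings. Both boundaries are overtwisted. So we can
construct $j$ as in theorem \ref{main}.

The torus $E$ lies in a ball, so its intersection number with any closed curve
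is zero. Local intersections are positive, and hence a closed curve with image
different from $E$ misses $E$. Lemma \ref{max}(a), applied to $|v|$, shows that
it misses $A_0$. Now apply steps $1^\circ$ and $2^\circ$ of theorem \ref{main}
first to $H$ and then to $W$, and finally step $3^\circ$. The curve lies in
$B$, and its image is $X$.
\end{proof}

\appendix
\chapter{Homotopy classes of the two domains}

The space of positively oriented complex structures on $\R^{2n}$ is homotopy
equivalent to $SO(2n)/U(n)$. It is simply connected and has $\pi_2=\Z$. For
$n\ge3$ it has $\pi_3=0$. Twice the primary difference class of two structures
on an oriented bundle is, up to sign, the difference of their first Chern
classes.

Consequently, over a complex whose group $H^2$ is torsion-free, two structures
with the same orientation and the same $c_1$ are homotopic in each of the
following cases: the complex has dimension at most two, or it has dimension
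three and $n\ge3$. This applies to $S$. Indeed, the monodromy minus the
identity has determinant $-1$, so $H^2(S)\cong H_1(S)=\Z$.

\begin{prop}\label{emb}
For $n\ge3$ the domains $A$ and $B$ embed in $\R^{2n}$ so that their almost
complex structures are homotopic to the restrictions of the standard structure
$j_0$.
\end{prop}

\begin{proof}
The manifold $S$ embeds in $\R^5$ \cite{H}. The normal bundle is oriented, has
rank two and has zero Euler class. So $S\times D^2$ embeds in $\R^5$.

$1^\circ$. The domain $B$ lies in $P\times\C^m\cong S\times\R^{2n-3}$, and
hence has an orientation preserving embedding in $\R^{2n}$. It deformation
retracts to a copy of $S$ in $P\setminus X$ lying over an interior point of
$\Sigma$. Along this copy the vectors dual to $a$, $b$ and $d\theta$ span a
trivial Lagrangian subbundle of $(TP,d\alpha)$. So $c_1(B)=0$, and the
structure of $B$ is homotopic to $j_0|_B$.

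$2^\circ$. Let $\iota:U\to\R^d$ be a codimension zero embedding of a compact
manifold, translated so that its first coordinate $\iota_1$ is positive. Let
$g(s)$ be the rotation of $\R^{d+1}$ by the angle $s$ in the plane of the first
and last coordinates. Then $(u,s)\mapsto g(s)(\iota(u),0)$ embeds
$U\times S^1$ in $\R^{d+1}$. Its differential is
$g(s)\cdot\operatorname{diag}(d\iota,\iota_1)$.

Apply this $2m+1$ times, starting from $S\times D^2\subset\R^5$. We get an
embedding of $A=S\times T^{2m+1}\times D^2$ in $\R^{2n}$. Composing it with a
reflection if necessary, we may assume that it preserves orientation. Use on
$A$ the frame dual to $a,b,d\tau$ and the coordinate differentials of the other
factors, ordered positively. Along $Z\times\{0\}$ the differential of the
embedding is homotopic to a product
$$
g_1(s_1)\cdots g_{2m+1}(s_{2m+1})\,h,
$$
where the $g_i$ are loops in $SO(2n)$ and $h:S\to GL^+(2n,\R)$.

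The homomorphism $\pi_1U(n)\to\pi_1SO(2n)$ is onto, so each loop $g_i$ can be
deformed into $U(n)$. Therefore the pull-back of $j_0$ is homotopic to
$h^{-1}j_0h$. This structure is pulled back from $S$ and has $c_1=0$ there. So
it is homotopic to a structure with constant coefficients in our frame. The
structure of $A$ also has constant coefficients along $Z\times\{0\}$, and $A$
deformation retracts to this submanifold.
\end{proof}

\end{document}
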